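\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\ph}{\varphi}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\haf}{haf}
\DeclareMathOperator{\re}{Re}

\title[Triviality with three and four components]{Triviality via displaced walks in five-dimensional $|\ph|^4$ theory with three and four components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For the $|\ph|^4$ model with three or four components, on a spatial lattice and in continuous time, we prove that critical scaling limits in five space-time dimensions are Gaussian at every coupling strength. We assume only that the limiting two-point function is locally bounded off the diagonal and decays. The conclusion extends to near-critical limits with vanishing field strength, and to higher dimensions. The theorems of Aizenman and Fr\"ohlich stop at two components because they use Griffiths' second inequality.

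Our main tool is a version of the tree diagram bound that does without this inequality. It is obtained by translating one walk of the random walk representation in time and estimating the force on it. A second tool is a Pohlmeyer-type criterion for Gaussianity that does not assume Euclidean invariance.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}\label{sec:intro}
This section fixes the model, states what we prove about it, and indicates where the ingredients are found.

Let $N\in\{3,4\}$, $d\ge5$ and $D:=d-1$. For $\lambda>0$ and $\nu\in\R$, the Hamiltonian lattice $|\ph|^4$ model, also called the quantum anharmonic crystal, has variables $\ph_x\in\R^N$, $x\in\Z^D$, and the Hamiltonian
\[
\sum_x\Big(-\tfrac12\Delta_{\ph_x}+\lambda|\ph_x|^4+\tfrac\nu2|\ph_x|^2\Big)+\tfrac12\sum_{\{x,y\}:\,x\sim y}|\ph_x-\ph_y|^2 .
\]
We work with its Euclidean path measure. For even $\ell\ge4$ put $\Lambda:=(\Z/\ell\Z)^D\times(\R/\ell\Z)$. Points are written $X=(x,t)$, the symbol $\int dX$ means $\sum_x\int dt$, and $X+s:=(x,t+s)$ for $s\in\R$. Take independent centred Gaussian fields $\ph^1,\dots,\ph^N$ on $\Lambda$ with covariance $(1-\partial_t^2-\Delta)^{-1}$, where $\Delta$ is the lattice Laplacian. The measure $\av{\cdot}_\ell$ arises from their law by normalised reweighting with
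\[
\exp\Big(-\int\big(\lambda|\ph(X)|^4+\tfrac{\nu-1}2|\ph(X)|^2\big)\,dX\Big).
\]
We write $\ph^a(f):=\int f\ph^a\,dX$, use $\av{F;F'}$ for covariances, and put
\[
G(X,Y):=\av{\ph^1(X)\ph^1(Y)},\qquad G(X):=G(0,X).
\]
The pair $(\lambda,\nu)$ is called \emph{massive} if, for some $\kappa>0$,
\begin{equation}\label{massive}
\sup_\ell\int G_\ell(X)\,e^{\kappa|X|}\,dX<\infty .
\end{equation}
In that case every weak limit point of $\av\cdot_\ell$ as $\ell\to\infty$ is called a \emph{massive state}. For such a state let $\Sigma_L$ be the variance of $\ph^1(\mathbf 1_{[0,L)^d})$.

Now take massive states $\av\cdot_j$ whose parameters $(\lambda_j,\nu_j)$ stay bounded, and scales $L_j\to\infty$. No uniformity in \eqref{massive} is required. Under $\av\cdot_j$ consider
\begin{equation}\label{rescale}
\Phi^a_j(f):=\Sigma_{L_j}^{-1/2}\,\ph^a\big(f(\cdot/L_j)\big),\qquad f\in C_c^\infty(\R^d),\quad 1\le a\le N .
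\end{equation}
If these variables converge jointly in distribution, the limit $\Phi$ is called a \emph{continuum limit}. The covariance of $\Phi^1$ is then given by a nonnegative measure $W$ on $\R^d$ in the difference variable. We call $\Phi$ \emph{regular} if on $\R^d\setminus\{0\}$ the measure $W$ has a locally bounded density that tends to $0$ at infinity. By the infrared bound, the \emph{field strength}
\[
Z:=\liminf_{j\to\infty}\,\Sigma_{L_j}/L_j^{d+2}
\]
is finite.

\begin{theorem}\label{main}
Let $N\in\{3,4\}$. A continuum limit $\Phi$ is a Gaussian field in each of the following cases:
\begin{enumerate}[label=(\Alph*)]
\item\label{A} $d=5$, $\Phi$ is regular, and $W$ is homogeneous of some degree;
\item\label{B} $d=5$, $\Phi$ is regular, and $Z=0$;
\item\label{C} $d\ge6$.
\end{enumerate}
\end{theorem}

For $N=1$ on $\Z^d$ with $d\ge5$, triviality is due to Aizenman \cite{A} and Fr\"ohlich \cite{F}, and \cite{F} also covers $N=2$. The case $N=1$, $d=4$ was settled by Aizenman and Duminil-Copin \cite{ADC} and extended to other interactions by Panis \cite{Pa}. All of these works start from the tree diagram bound, whose proof uses that a walk, once removed from the system, can only lower the remaining correlations. This is an instance of Griffiths' second inequality for $O(N)$-invariant observables, and it is not available for $N\ge3$. The recent approach of \cite{DMPS} is likewise applied only to $N\le2$. For $N\ge3$ there are renormalisation group results at weak coupling, see \cite{BBS}, and for $N=3,4$ there is the Simon inequality of \cite{AS}. We know of no earlier theorem that gives Gaussianity for $N\ge3$ and $d=5$ at arbitrary coupling.

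We never remove a walk. Instead we slide it along the time axis until it is far from the other walks. Its own weight does not change along the way, and the force that the other walks exert on it can be estimated by inequalities that do hold for $N=3,4$. The outcome is Proposition~\ref{tree}, a tree diagram bound for the \emph{spatial projections} of the walks. It is stated with some companion estimates in Section~\ref{sec:estimates}, and these are proved in Sections~\ref{sec:walks}--\ref{sec:RP}.

For $d=5$ the projections live in $\Z^4$, so the bound is marginal and only yields case \ref{B}. To reach case \ref{A} we supplement it by Theorem~\ref{criterion}, a criterion for fields with canonical scaling. The division according to the value of $Z$ goes back to the discussion of $d=4$, $N\le 2$ in \cite{F,ACF}. The proof of Theorem~\ref{main} is assembled in Section~\ref{sec:final}.

To apply the theorem at the critical point, put
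\[
\nu_c(\lambda):=\inf\{\nu:\ (\lambda,\nu')\text{ is massive for all }\nu'\ge\nu\}.
\]
This number is finite: $\nu\ge1$ is massive by \eqref{walk} below, and very negative $\nu$ gives long-range order, see \cite{DLP}. A \emph{critical state} is a limit point of massive states as $\nu\downarrow\nu_c(\lambda)$; compare Remark~\ref{open}. Its \emph{scaling limit}, if it exists, is the limit of \eqref{rescale} in this fixed state as $L\to\infty$ through the reals.

\begin{corollary}\label{cor}
For $N\in\{3,4\}$, $d\ge5$ and every $\lambda>0$, each regular scaling limit of a critical state is Gaussian.
\end{corollary}

\begin{remark}
Continuous time is essential to the proof, so we make no claim for the Euclidean lattice $\Z^5$. Also not covered are $d=4$, $N\ge5$, sequences with $\lambda_j\to\infty$, and five-dimensional limits that have $Z>0$ and are not scale invariant. Concerning the last case, see \cite{Ba} for an axiomatic result under an irreducibility assumption.
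\end{remark}

Constants $c,C,C_k$ may change from line to line. They may depend on $d$ and on upper bounds for $\lambda$ and $|\nu|$. Except in the proof of Proposition~\ref{RP}\ref{RPa}, they do not depend on the constants in \eqref{massive}.

\section{Deviations from Wick's rule}\label{sec:estimates}
Put $u:=\ph^1+i\ph^2$. Put $v:=\ph^3$ if $N=3$, and $v:=\ph^3+i\ph^4$ if $N=4$. A \emph{monomial} in some fields is a product of their values at finitely many, not necessarily distinct, points. Its \emph{Wick value} is its expectation when the components of $\ph$ are replaced by independent centred Gaussian fields with covariance $G$. The Wick value of $\prod_i\ph^1(Y_i)$ is denoted by $\haf_G(Y_1,\dots,Y_{2k})$.

The first lemma is a form of Bricmont's Gaussian inequality \cite{Br}. Both it and the next lemma hold in finite volume and in massive states.

\begin{lemma}\label{gauss}
The expectation of a monomial in $u,\bar u,v,\bar v$ lies between $0$ and its Wick value. The expectation of a monomial in $\ph^1,\dots,\ph^N$ at the points $Y_1,\dots,Y_{2k}$ lies between $0$ and $\haf_G(Y_1,\dots,Y_{2k})$.
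\end{lemma}

\begin{lemma}\label{pair}
Let $F$ be a monomial in $\ph^1$, or the real part of a monomial in $u,\bar u$, at the points $Y_1,\dots,Y_{2k}$. Then for every component $a$,
\begin{equation}\label{paireq}
\big|\av{\ph^a(X)\ph^a(X');F}\big|\le C_k\sum_{j}G(X,Y_j)\,\haf_G\big(X',(Y_i)_{i\ne j}\big).
\end{equation}
For $a=3$ the covariance is nonpositive.
\end{lemma}

\begin{remark}\label{open}
Lemma~\ref{pair} gives $|\partial_\nu G_\ell|\le C\,G_\ell*G_\ell$. The reciprocal of the integral in \eqref{massive} is therefore Lipschitz in $\nu$, uniformly in $\ell$. It follows that for every $\kappa>0$ the supremum in \eqref{massive} diverges as $\nu\downarrow\nu_c$. In this sense the correlation length diverges at $\nu_c$.
\end{remark}

The following proposition is our main estimate.

\begin{proposition}\label{tree}
Consider a massive state and a continuous $f\ge0$ on $\Z^D\times\R$ with compact support. Put $M:=\ph^1(f)$, $V:=\av{M^2}$ and $h:=G*f+f$. Then for all $k\ge1$,
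\begin{equation}\label{treeeq}
0\le(2k+1)V\av{M^{2k}}-\av{M^{2k+2}}\le C_kV^{k-1}\sum_{x\in\Z^D}\Big(\int_\R h(x,t)^2\,dt\Big)^2 .
\end{equation}
\end{proposition}

The middle term is the error in the Gaussian identity $\av{Mg(M)}=V\av{g'(M)}$ for $g(M)=M^{2k+1}$. For $k=1$ it is minus the fourth cumulant, which the usual tree diagram bound would estimate by $\sum_x\int h^4\,dt$. In \eqref{treeeq} the two pairs of lines have to meet at the same site, but not at the same time.

Finally we collect what is needed from reflection positivity. Let $\mathcal N$ be the set of unit vectors in $\R^D$ parallel to some $e_i$ or $e_i\pm e_j$, $i\neq j$. Write momenta as $p=(q,\omega)\in[-\pi,\pi]^D\times\R$, and put $\varepsilon(q):=\sum_i(2-2\cos q_i)$.

\begin{proposition}\label{RP}
Every massive state has the following properties.
\begin{enumerate}[label=(\alph*)]
\item\label{RPa} For each $n\in\mathcal N$, the field $(\ph^1,\ph^2)$ is invariant under the reflection $\vartheta$ in $\{x\cdot n=0\}$, and $\av{P\,\vartheta P}\ge0$ for all real polynomials $P$ in its values on $\{x\cdot n>0\}$.
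\item\label{RPb} $0\le\hat G(p)\le(\omega^2+\varepsilon(q))^{-1}$, and $\hat G$ is nonincreasing in the modulus of each coordinate of $p$.
\item\label{RPc} $cL^d\le\Sigma_L\le CL^{d+2}$ for $L\ge1$.
\end{enumerate}
\end{proposition}

\section{Gaussianity of fields with canonical scaling}\label{sec:criterion}
This section does not refer to the lattice model. Let $(\Phi^1,\Phi^2)$ be a translation invariant random field on $\R^4\times\R$, indexed by test functions, with moments of all orders and with vanishing moments of odd order. Suppose that it is reflection invariant and reflection positive with respect to the hyperplanes $\{x\cdot n=0\}$, $n\in\mathcal N$. Suppose also that its moments have densities, and that both components have the covariance $W(X-Y)$. For odd $m\ge3$ put
\begin{align*}
\mathcal S(X_0,\dots,X_m)&:=\E\Big[\Phi^2(X_0)\Phi^2(X_1)\prod_{i=2}^m\Phi^1(X_i)\Big],\\
\mathcal D(X_0,\dots,X_m)&:=W(X_0-X_1)\,\E\Big[\prod_{i=2}^m\Phi^1(X_i)\Big]-\mathcal S(X_0,\dots,X_m).
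\end{align*}

\begin{theorem}\label{criterion}
Assume that $W$ is homogeneous of degree $-3$ with $0\le W(X)\le C|X|^{-3}$, that all moment densities lie between $0$ and $\haf_W$, and that
\begin{equation}\label{Dbound}
0\le\mathcal D(X_0,\dots,X_m)\le C_m\sum_{j=2}^mW(X_0-X_j)\,\haf_W\big((X_i)_{i\ne0,j}\big).
\end{equation}
Then $\mathcal D=0$ almost everywhere.
\end{theorem}

For Euclidean invariant fields, canonical scaling implies freeness by Pohlmeyer's theorem \cite{Po}. Here there is no symmetry between space and time. We will integrate out the time of $X_0$, which loses nothing because $\mathcal D$ has a sign.

The first step is spatial isotropy. The idea of deducing it from reflection positivity, by continuation in the rotation angle, appears in recent work on three-dimensional models \cite{Q,R}. We include a proof of the version that we need.

\begin{lemma}\label{radial}
Let $w$ be a function on $\R^4$ with $|w(x)|\le C|x|^{-2}$. If the kernel $w(x-y)$ is symmetric, and is reflection invariant and reflection positive for all $n\in\mathcal N$, then $w$ is radial.
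\end{lemma}

\begin{proof}
By the spectral theorem (see \cite[Chapter~6]{GJ}), for each $n\in\mathcal N$ there is a positive measure $\mu_n$ on $[0,\infty)\times n^\perp$ such that
\begin{equation}\label{spectral}
w(x)=\int e^{-E\,x\cdot n+iq\cdot x}\,d\mu_n(E,q),\qquad x\cdot n>0,
\end{equation}
at first in the sense of distributions. Testing with approximate identities gives $\int e^{-Es}d\mu_n\le Cs^{-2}$. Hence $w$ has a version that is continuous off the origin, and it continues holomorphically in $x\cdot n$ to the right half-plane, with the bound $C(\re x\cdot n)^{-2}$.

Put $x_1+x_2=1+a$, $x_1-x_2=1+b$ and $x_3=x_4=0$. If one of $a,b$ is positive, then $w$ is holomorphic in the other on the right half-plane, and bounded by $2C$. By the classical cross theorem (see \cite[Chapter~5]{JP}), such a function extends holomorphically to $\{|\arg a|+|\arg b|<\pi/2\}$ with the same bound. This set contains $(s+y,s-y)$ for all complex $y$ with $|y|<s$.

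Thus $y\mapsto w(1+s,y,0,0)$ is holomorphic and bounded by $2C$ on $\{|y|<s\}$. By \eqref{spectral} it is the Fourier transform of a finite positive measure, so
\[
\int e^{-E(1+s)\pm q_2y}\,d\mu_{e_1}\le2C,\qquad 0<y<s .
\]
Letting $y\uparrow s$ and then $s\to\infty$, we find that $|q_2|\le E$ holds $\mu_{e_1}$-almost everywhere.

Fix $r>0$, $x_3$, $x_4$ and put $g(\theta):=w(r\cos\theta,r\sin\theta,x_3,x_4)$. At the complex angle $\theta+i\chi$ with $|\theta|<\pi/2$, the exponent in \eqref{spectral} for $n=e_1$ has real part
\[
-r\cos\theta\,(E\cosh\chi+q_2\sinh\chi)\le-Ere^{-|\chi|}\cos\theta .
\]
So $g$ is holomorphic in this strip and bounded by $Ce^{2|\chi|}(r\cos\theta)^{-2}$. Since $g$ has period $\pi/2$, it is entire and $O(e^{2|\chi|})$. Shifting the contour shows that its Fourier coefficients at $e^{4ij\theta}$, $j\ne0$, vanish. Hence $g$ is constant. The same applies in every coordinate plane, and these rotations generate $SO(4)$.
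\end{proof}

\begin{proof}[Proof of Theorem~\ref{criterion}]
a) Write $P_t$ for the translate in time by $t$ of a polynomial $P$ in the smeared fields. For odd polynomials $P,P'$ supported on one side of a reflection hyperplane put
\[
B(P,P'):=\int_\R\E[P_t\,\vartheta P']\,dt .
\]
Every pairing of the arguments joins $P_t$ to $\vartheta P'$, so the integrand is $O((1+|t|)^{-3})$. The form $B$ is symmetric. It is positive semidefinite, as one sees by applying reflection positivity to $T^{-1/2}\int_0^TP_t\,dt$ and letting $T\to\infty$.

In particular Lemma~\ref{radial} applies to $w(x):=\int W(x,t)\,dt$. Being homogeneous of degree $-2$, the function $w$ is a multiple of $|x|^{-2}$, and so it is harmonic on $\R^4\setminus\{0\}$.

b) Fix $0\le\eta\in C_c^\infty(\R)$ with integral $1$. Integrate $\mathcal S$ and $\mathcal D$ over all times against $\prod_{i\ge1}\eta(t_i)$, with no cutoff on $t_0$. This gives locally integrable functions $\bar{\mathcal S},\bar{\mathcal D}$ of $\xi=(x_0,\dots,x_m)\in(\R^4)^{m+1}$. Let $\mathcal O$ be the set of those $\xi$ near which the distribution $\Delta_{x_0}\bar{\mathcal S}$ vanishes. Tested against $\alpha_0\otimes\dots\otimes\alpha_m$, this distribution equals
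\begin{equation}\label{tested}
\int_\R\E\Big[\Phi^2(\Delta\alpha_0\otimes\eta)_t\;\Phi^2(\alpha_1\otimes\eta)\prod_{i\ge2}\Phi^1(\alpha_i\otimes\eta)\Big]\,dt .
\end{equation}
Suppose that a hyperplane with normal $e_1$ strictly separates $x_0$ from the other points, and that each $\alpha_i$ is supported close to $x_i$. Then $P:=\Phi^2(\Delta\alpha_0\otimes\eta)$ satisfies $B(P,P)=0$, because $w$ is harmonic. By the Cauchy--Schwarz inequality for $B$, the integral \eqref{tested} vanishes. So such $\xi$ belong to $\mathcal O$.

c) We enlarge this set by an argument of Reeh--Schlieder type. Let $\xi\in\mathcal O$ and $n\in\mathcal N$. Suppose that the points fall into a back group and a front group whose $n$-coordinates are separated by a gap $\gamma>0$. We claim that translating the front group by $s_0n$, for any $s_0>-\gamma$, leads to a point of $\mathcal O$.

Let $\alpha_i$ be supported in the ball of radius $\rho$ about $x_i$, with $\rho$ small. Let $I_t(s)$ be the integrand in \eqref{tested} after the front group has been translated by $sn$. It is a matrix element of the self-adjoint contraction semigroup of translations in direction $n$. Therefore it is holomorphic on $\{\re s>2\rho-\gamma\}$, and bounded there uniformly in $t$.

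For real $s$ the moment bound gives $|I_t(s)|\le C(1+|t|)^{-3}$, uniformly in $s$. The two-constants theorem, applied in the two quadrants, yields
\[
|I_t(s)|\le C(1+|t|)^{-3/2}\qquad\text{for }|\arg(s+\gamma-2\rho)|<\pi/4 .
\]
So $\int I_t(s)\,dt$ is holomorphic in this sector. It vanishes for small real $s$, hence identically, and the claim follows.

As a consequence, $x_0$ can be moved alone along $n$ without leaving $\mathcal O$, provided it does not touch any of the \emph{walls} $\{x:(x-x_i)\cdot n=0\}$, $i\ge1$. Indeed, first translate the points ahead of $x_0$ by $-sn$, and then translate them together with $x_0$ by $sn$. (If a group is empty, use translation invariance.)

d) Given $x'=(x_1,\dots,x_m)$, let $S(x')$ be the set of points that lie on two nonparallel walls. It is a finite union of affine $2$-planes and contains $x_1,\dots,x_m$. A point $x_0\notin S(x')$ can be moved a little in four independent directions. Membership of $(x_0,x')$ in $\mathcal O$ is therefore locally constant on the connected set $\R^4\setminus S(x')$. By b), it holds on all of this set.

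Since $w(x_0-x_1)$ is harmonic there too, $\Delta_{x_0}\bar{\mathcal D}=0$ on the open set $\{x_0\notin S(x')\}$. Cover this set by countably many products of balls and use Fubini's theorem. It follows that for almost every $x'$ the function $\bar{\mathcal D}(\cdot,x')$ is harmonic off $S(x')$.

From $\mathcal S\ge0$ and \eqref{Dbound} we obtain
\[
0\le\bar{\mathcal D}(x_0,x')\le C(x')\min\Big(|x_0-x_1|^{-2},\ \sum_{j\ge2}|x_0-x_j|^{-2}\Big),
\]
with $C(x')<\infty$ almost everywhere. For distinct $x_1,\dots,x_m$ the right-hand side is bounded in $x_0$ and vanishes at infinity. The closed set $S(x')$ is polar, hence removable for bounded harmonic functions. Liouville's theorem now gives $\bar{\mathcal D}=0$. As $\mathcal D\ge0$ and $\eta$ was arbitrary, $\mathcal D=0$.
\end{proof}

\section{Walks and correlation inequalities: Proof of Lemma~\ref{gauss}}\label{sec:walks}
We work in finite volume and omit the index $\ell$. It is convenient to enlarge the class of models. We allow $\nu$ to be a continuous function on $\Lambda$. On each spatial edge $e=\{x,y\}$ we replace the term $-\ph_x\cdot\ph_y$ of the action by
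\[
-J^u_e\re(u_x\bar u_y)-J^v_e\re(v_x\bar v_y),\qquad J_e^u,J_e^v\in[0,1],
\]
leaving the on-site terms unchanged. We call such a model \emph{isotropic} if $J^u=J^v=:J$. Lemmas~\ref{gauss} and~\ref{pair} will be proved for all isotropic models.

Each of these measures is the limit, with all moments, of its time discretisations, which are ferromagnetic $|\ph|^4$ models on finite graphs. Inequalities for the latter therefore carry over.

Let $\mathcal U$ be the convex cone generated by the real parts of monomials in $u,\bar u$, and define $\mathcal V$ in the same way from $v,\bar v$. Monomials in $\ph^1$ belong to $\mathcal U$, and monomials in $\ph^3$ belong to $\mathcal V$. The next inequalities are due to Dunlop \cite{Du} and to Kunz, Pfister and Vuillermot \cite{KPV}.

\begin{lemma}\label{ginibre}
For $F,F'\in\mathcal U$ and $H,H'\in\mathcal V$,
\[
\av{F;F'}\ge0,\qquad\av{H;H'}\ge0,\qquad\av{F;H}\le0 .
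\]
\end{lemma}

\begin{proof}
We recall the argument on a finite graph. Write $u=re^{i\alpha}$ and $v=\rho e^{i\beta}$, with $\beta\in\{0,\pi\}$ if $N=3$. Mark an independent copy by a tilde. Let $\mathcal C$ be the convex cone generated by products of the functions
\[
r_x\pm\tilde r_x,\quad\tilde\rho_x\pm\rho_x,\quad\cos(m\cdot\alpha)\pm\cos(m\cdot\tilde\alpha),\quad\cos(m\cdot\tilde\beta)\pm\cos(m\cdot\beta),
\]
where $m$ is an integer vector. Then $F\pm\tilde F\in\mathcal C$ for $F\in\mathcal U$, and $\tilde H\pm H\in\mathcal C$ for $H\in\mathcal V$. After expanding the pair interaction, it suffices to show that elements of $\mathcal C$ have nonnegative integral under the doubled single-site measures.

For the angles this is Ginibre's inequality \cite{Gi}. For the radii, note that
\[
-2\lambda(r^2\rho^2+\tilde r^2\tilde\rho^2)=-\lambda(r^2+\tilde r^2)(\rho^2+\tilde\rho^2)+\lambda(r^2-\tilde r^2)(\tilde\rho^2-\rho^2),
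\]
and expand the exponential of the last term. The remaining measure is invariant under $r\leftrightarrow\tilde r$ and, separately, under $\rho\leftrightarrow\tilde\rho$. Each term therefore has integral zero or a nonnegative integrand.
\end{proof}

We next recall the random walk representation of Brydges, Fr\"ohlich and Spencer \cite{BFS} and Dynkin \cite{Dy}, for an isotropic model. The Gaussian covariance is $\mathcal L^{-1}$ with $\mathcal L:=1+2D-\partial_t^2-J$. This is the Green function of a killed process that diffuses in $t$ and jumps in $x$. Its local time is a continuous function $\tau:\Lambda\to[0,\infty)$. Let $Q_{XY}$ be the distribution of $\tau$ under the unnormalised measure on paths from $X$ to $Y$. It is a finite measure, characterised by
\[
\int e^{-\int\tau\,d\mu}\,Q_{XY}(d\tau)=(\mathcal L+\mu)^{-1}(X,Y)\qquad\text{for finite measures }\mu\ge0 .
\]
Differentiation in $\mu$ shows that marking a point cuts the walk in two:
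\begin{equation}\label{mark}
\tau(U)\,Q_{XY}(d\tau)=(Q_{XU}*Q_{UY})(d\tau).
\end{equation}
For continuous $\tau\ge0$ let $\mathcal Z(\tau)$ be the Gaussian expectation of
\[
\exp\Big(-\int\big(\lambda(|\ph|^2+2\tau)^2+\tfrac{\nu-1}2(|\ph|^2+2\tau)\big)\,dX\Big),
\]
and let $\av\cdot_\tau$ be the corresponding probability measure. It is the isotropic model with $\nu$ replaced by $\nu+8\lambda\tau$. For a collection of pairs $\pi=(X_1Y_1|\cdots|X_kY_k)$ put
\[
A_\tau(\pi):=\int\frac{\mathcal Z(\tau+\tau_1+\dots+\tau_k)}{\mathcal Z(\tau)}\prod_{i=1}^kQ_{X_iY_i}(d\tau_i)\ge0,\qquad A:=A_0 .
\]
The representation states that
\begin{equation}\label{walk}
\Big\langle\prod_{i=1}^{2k}\ph^{a_i}(Y_i)\Big\rangle_\tau=\sum_\pi A_\tau(\pi),
\end{equation}
where $\pi$ runs over those pairings of $Y_1,\dots,Y_{2k}$ that only join points with equal \emph{colours} $a_i$. When we expand monomials in $u,\bar u$, a pair $u\bar u$ carries the factor $2$, and the pairs $uu$ and $\bar u\bar u$ carry the factor $0$. Directly from the definition,
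\begin{equation}\label{condition}
A(XY|\pi)=\int Q_{XY}(d\tau)\,\frac{\mathcal Z(\tau)}{\mathcal Z(0)}\,A_\tau(\pi).
\end{equation}

\begin{proof}[Proof of Lemma~\ref{gauss}]
Nonnegativity follows from \eqref{walk}. Let $F$ be a monomial in $u,\bar u$. By \eqref{walk}, the walk starting at an additional factor $\bar u(X)$ can be given the unused colour $3$. Lemma~\ref{ginibre} then gives
\[
\av{\bar u(X)F}=2\sum_Y\av{\ph^3(X)\ph^3(Y)\,F/u(Y)}\le2\sum_YG(X,Y)\av{F/u(Y)},
\]
where $Y$ runs over the arguments of the factors $u$ in $F$. Induction proves the bound for monomials in $u,\bar u$, hence for monomials in $\ph^1$. By $O(N)$ symmetry it also holds for monomials $H$ in $v,\bar v$. For products we use $\av{FH}=\av{\re F\re H}\le\av F\av H$. Finally, every sum \eqref{walk} is at most the sum in which all colours equal $1$.
\end{proof}

For the model of Section~\ref{sec:intro}, the infrared bound of \cite{FSS} also carries over from the time discretisations:
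\begin{equation}\label{IR}
\hat G_\ell(p)\le(\omega^2+\varepsilon(q))^{-1},\qquad p\ne0 .
\end{equation}
It implies
\begin{equation}\label{local}
\av{(\ph^1(X+t)-\ph^1(X))^2}_\ell\le C|t|,\qquad G_\ell(0)\le C,
\end{equation}
the second for massive parameters and large $\ell$. With Lemma~\ref{gauss} this gives tightness on the space of continuous fields. It also gives locally uniform convergence of all correlation functions along the subsequences that define massive states.

\section{Covariances with invariant observables: Proof of Lemma~\ref{pair}}\label{sec:cov}
We cannot determine the sign of the covariance of an $O(N)$-invariant observable with $F$. However, we can bound its modulus by the weight of the walks that connect it to $F$. Given \emph{inner} points $X_1,\dots,X_{2m}$ and \emph{outer} points $Y_1,\dots,Y_{2k}$, let $R_\tau(X_1,\dots,X_{2m})$ be the sum of $A_\tau(\pi)$ over all pairings $\pi$ of these points that join some inner point to some outer point.

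\begin{lemma}\label{cov}
In an isotropic model the following bounds hold, with $C_k$ independent of $\tau$.
\begin{enumerate}[label=(\alph*)]
\item For $F$ as in Lemma~\ref{pair} and every $a$,
\[
|\av{\ph^a(X_1)\ph^a(X_2);F}_\tau|\le C_kR_\tau(X_1,X_2).
\]
\item For $F=\prod_i\ph^1(Y_i)$,
\[
\big|\av{(\ph(X_1)\cdot\ph(X_2))(\ph(X_3)\cdot\ph(X_4));F}_\tau\big|\le C_kR_\tau(X_1,\dots,X_4).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
We write $O(R)$ for terms bounded in modulus by $C_kR_\tau$.

(a) Call the covariance $c_a$. In \eqref{walk}, the pairings that join $X_1$ to $X_2$ contribute the same amount for every $a$. Hence $c_a=c_3+O(R)$. Lemma~\ref{ginibre} gives $c_3\le0$ and $c_1+c_2\ge0$. Therefore $c_3=O(R)$, and then $c_a=O(R)$ for all $a$.

(b) For each of the three pairings $\sigma$ of the inner points put
\[
\delta(\sigma):=\sum_{\sigma'}\big(A_\tau(\sigma|\sigma')-A_\tau(\sigma)A_\tau(\sigma')\big),
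\]
where $\sigma'$ runs over the pairings of the outer points. By \eqref{walk}, the covariance in question equals
\[
N^2\delta(12|34)+N\delta(13|24)+N\delta(14|23)+O(R).
\]
Put $P:=\re\big(u(X_1)u(X_2)\bar u(X_3)\bar u(X_4)\big)$ and $H:=\prod_i\ph^3(Y_i)$. Lemma~\ref{ginibre} and \eqref{walk} yield
\begin{align*}
0&\ge\av{P;H}_\tau=4\delta(13|24)+4\delta(14|23),\\
0&\le\av{P;F}_\tau=4\delta(13|24)+4\delta(14|23)+O(R).
\end{align*}
Thus $\delta(13|24)+\delta(14|23)=O(R)$. Permuting the inner points, we get the same bound for the sum of any two of the three numbers $\delta(\sigma)$. So each of them is $O(R)$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{pair}]
The sign comes from Lemma~\ref{ginibre}. Sorting the pairings by the partner of $X$ gives
\[
R_0(X,X')=\sum_j\Big\langle\ph^3(X)\ph^3(Y_j)\,\ph^1(X')\prod_{i\ne j}\ph^1(Y_i)\Big\rangle .
\]
By Lemmas~\ref{ginibre} and~\ref{gauss} this is at most the sum in \eqref{paireq}. Now apply Lemma~\ref{cov}(a).
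\end{proof}

\section{Displacing a walk in time: Proof of Proposition~\ref{tree}}\label{sec:displace}
We work with the model of Section~\ref{sec:intro} in a large finite volume. Put $F:=M^{2k}$ and $f^a(X):=f(X-a)$ for $a\in\R$, and define $\tau^a$ in the same way. From now on the $2k$ outer points in $R_\tau$ are integrated against $f$. Consider
\[
e(a):=V\av F-\av{\ph^3(f^a)^2F}.
\]
By Lemma~\ref{pair}, $e(a)\ge0$. Counting pairings in \eqref{walk} gives $\av{M^{2k+2}}=(2k+1)\av{\ph^3(f)^2F}$. So the quantity to be estimated in \eqref{treeeq} is $(2k+1)e(0)$.

Introduce the measure
\[
\mathbf Q_a(d\tau):=\frac{\mathcal Z(\tau)}{\mathcal Z(0)}\iint f^a(X)f^a(Y)\,Q_{XY}(d\tau)\,dX\,dY .
\]
By \eqref{walk} and \eqref{condition}, $\av{\ph^3(f^a)^2F}=\int\av F_\tau\,\mathbf Q_a(d\tau)$. The decisive point is that $\mathcal Z(\tau^a)=\mathcal Z(\tau)$, so that $\mathbf Q_a$ is the image of $\mathbf Q_0$ under $\tau\mapsto\tau^a$. Hence
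\begin{equation}\label{difference}
e(0)-e(b)=\int\big(\av F_{\tau^b}-\av F_\tau\big)\,\mathbf Q_0(d\tau).
\end{equation}

\subsection{The force on a fixed walk}
Let $\mathcal B(X)$ consist of $X$ and its $2D$ spatial neighbours. Let $K$ be the kernel of $(1-\partial_t^2)^{-1}$ on $\R/\ell\Z$. It satisfies $|K'|\le K$, $\int K=1$ and $K(0)\ge\frac12$. Put
\begin{align*}
B_\tau(X,s):={}&f(X+s)\av{\ph^1(X)M^{2k-1}}_\tau+\tau(X+s)R_\tau(X,X+s)\\
&+\sum_{Y\in\mathcal B(X+s)}R_\tau(X,Y)+R_\tau(X,X+s,X+s,X+s).
\end{align*}

\begin{lemma}\label{force}
For every continuous $\tau\ge0$ and $0\le b\le\ell$,
\[
|\av F_{\tau^b}-\av F_\tau|\le C_k\int_0^bda\int dX\int ds\;K(s)\,\tau^a(X)\,B_{\tau^a}(X,s).
\]
\end{lemma}

\begin{proof}
Regard $\av\cdot_\tau$ as a reweighting of independent Gaussian processes with covariance $K$, one for each site and component. Gaussian integration by parts gives, for polynomials $\Psi$,
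\begin{equation}\label{IBP}
\av{\ph^i(x,s)\Psi}_\tau=\int K(s-s')\Big\langle\frac{\delta\Psi}{\delta\ph^i(x,s')}-\Gamma^i(x,s')\Psi\Big\rangle_\tau\,ds',
\end{equation}
where
\[
\Gamma(x,s):=\big(4\lambda|\ph(x,s)|^2+8\lambda\tau(x,s)+\nu-1+2D\big)\ph(x,s)-\sum_{y\sim x}\ph(y,s).
\]
Take $\Psi=\ph^i(x,t)(F-\av F_\tau)$ and sum over $i$. The term in which the derivative hits $\ph^i(x,t)$ vanishes, because the other factor is centred. For $c(s,t):=\av{\ph(x,s)\cdot\ph(x,t);F}_\tau$ we obtain
\[
c(s,t)=\int K(s-s')\Big(2kf(x,s')\av{\ph^1(x,t)M^{2k-1}}_\tau-\av{\Gamma(x,s')\cdot\ph(x,t);F}_\tau\Big)\,ds' .
\]
So $\partial_sc$ exists and is jointly continuous. As $c$ is symmetric, it is continuously differentiable, and the derivative of $t\mapsto c(t,t)$ is $2(\partial_sc)(t,t)$. We estimate the covariances in the last display by Lemma~\ref{cov} and use $|K'|\le K$. For $c_\tau(X):=\av{|\ph(X)|^2;F}_\tau$ this gives
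\begin{equation}\label{gradient}
|\partial_tc_\tau(X)|\le C_k\int K(s)B_\tau(X,s)\,ds .
\end{equation}
If $\tau$ is smooth in time, then integration by parts on the time circle shows that
\[
\frac d{da}\av F_{\tau^a}=4\lambda\int(\partial_t\tau^a)\,c_{\tau^a}\,dX=-4\lambda\int\tau^a\,\partial_tc_{\tau^a}\,dX .
\]
Together with \eqref{gradient}, this proves the lemma for smooth $\tau$.

In fixed volume, $\mathcal Z$ is positive, bounded, and continuous in the supremum norm. So $A_\tau(\pi)$ is continuous in $\tau$, and is locally bounded in $\tau$ uniformly in the points. The general case follows by mollifying $\tau$ and using dominated convergence.
\end{proof}

\subsection{Averaging over the walk}
Insert Lemma~\ref{force} into \eqref{difference}, and use once more that $\tau^a$ has distribution $\mathbf Q_a$:
\begin{equation}\label{averaged}
|e(0)-e(b)|\le C_k\int_0^\ell da\int dX\int ds\;K(s)\int\tau(X)B_\tau(X,s)\,\mathbf Q_a(d\tau).
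\end{equation}
Each term of $B_\tau$ contains just one factor $A_\tau(\pi)$. This allows us to average over $\tau$ without comparing $\av\cdot_\tau$ with $\av\cdot$.

Indeed, by \eqref{mark} and \eqref{condition}, the innermost integral is a sum of at most $C_k$ smeared weights $A(\pi)$ of the original model. Call the elements of $\mathcal B':=\{X\}\cup\mathcal B(X+s)$ \emph{local} points. Each $\pi$ that occurs consists of
\begin{itemize}
\item two pairs, each joining a point smeared with $f^a$ to a local point;
\item $j$ pairs, each joining a point smeared with $f$ to a local point;
\item at most one pair of local points;
\item $r$ pairs of points smeared with $f$.
\end{itemize}
Here $(j,r)$ is $(2,k-1)$ or $(4,k-2)$, except for the first term of $B_\tau$. For that term $(j,r)=(1,k-1)$, and there is the additional factor $f(X+s)$.

To bound $A(\pi)$, place $\bar u$ at the smeared end and $u$ at the local end of each pair of the first two kinds. Place $u$ and $\bar u$ at the ends of the local pair, and $\ph^3$ at both ends of each of the last $r$ pairs. By \eqref{walk}, the expectation of this monomial is at least $A(\pi)$. By Lemma~\ref{gauss}, it is at most its Wick value. In the Wick value every smeared $\bar u$ is paired with a local point, since all factors $u$ are local. Using $G\le G(0)\le C$, we get
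\[
A(\pi)\le C_kV^r\max_{Y\in\mathcal B'}(G*f^a)(Y)^2\,\max_{Y'\in\mathcal B'}(G*f)(Y')^j .
\]
The Cauchy--Schwarz inequality gives $(G*f)^2\le G(0)V$. In all three cases we therefore arrive at
\[
\int\tau(X)B_\tau(X,s)\,\mathbf Q_a(d\tau)\le C_kV^{k-1}\sum_{Y,Y'\in\mathcal B'}h(Y-a)^2\,h(Y')^2 .
\]
Put $H(x):=\int h(x,t)^2\,dt$. In \eqref{averaged}, integrate first over $a$, then over the time coordinate of $X$, and then over $s$. This yields
\begin{equation}\label{finiteb}
|e(0)-e(b)|\le C_kV^{k-1}\sum_x\ \sum_{|y-x|\le1,\ |y'-x|\le1}H(y)H(y')\le C_kV^{k-1}\sum_xH(x)^2 .
\end{equation}

Now fix $b$ and let $\ell\to\infty$. The functions $h$ are uniformly bounded and converge locally uniformly, and by \eqref{massive} they have uniformly integrable tails. So \eqref{finiteb} holds in the massive state, for every $b\ge0$. In that state Lemma~\ref{pair} gives
\[
e(b)\le C_kV^k\av{\ph^1(f^b)\ph^1(f)}\longrightarrow0\qquad\text{as }b\to\infty .
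\]
This completes the proof of Proposition~\ref{tree}.\qed

\section{Reflections and the two-point function: Proof of Proposition~\ref{RP}}\label{sec:RP}
\subsection{Coordinate reflections}
The torus measures are reflection positive in time, and in the spatial coordinate hyperplanes both through sites and through edges. Consequently, the Fourier transform of $G$ in all variables but one is a mixture of decaying exponentials in the modulus of the remaining variable. This gives the monotonicity in \ref{RPb}, as in \cite[Section~5]{ADC}. The bound in \ref{RPb} is \eqref{IR}.

The upper bound in \ref{RPc} follows from \ref{RPb} by splitting the momentum integral at $|p|=1/L$. For the lower bound, apply \eqref{IBP} with $\tau=0$, $i=1$ and $\Psi=\ph^1(x,s)$. Together with Lemma~\ref{gauss} this gives
\[
\tfrac12\le K(0)\le C\big(G(0)+G(0)^2\big),
\]
so that $G(0)\ge c$. By \eqref{local}, $G(0,t)\ge c/2$ for $t$ in a fixed interval around $0$. Since $G\ge0$, it follows that $\Sigma_L\ge cL^d$.

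\subsection{Diagonal reflections}
It remains to prove \ref{RPa} for the reflection that exchanges $x_1$ and $x_2$. This needs an argument, because on the torus the reflection does not fix the opposite hyperplane $\Pi:=\{x_1-x_2\equiv\ell/2\}$ pointwise.

Let $\av\cdot^s$ be the isotropic model with $J_e=s$ on the edges that meet $\Pi$, and $J_e=1$ elsewhere. For $s=0$ the sites of $\Pi$ decouple, and the two halves are conditionally independent given the field on $\{x_1=x_2\}$. So $\av\cdot^0$ is reflection positive. It thus suffices to show that $\av F^1-\av F^0\to0$ as $\ell\to\infty$, whenever $F$ is the real part of a monomial in $u,\bar u$ at fixed points $Y_i$.

Let $\av\cdot^*$ be the model with $J^u_e=1$ and $J^v_e=s$ on the edges that meet $\Pi$. Let $G^*_a$ be the two-point function of its component $a$, and let $G^s$ be that of $\av\cdot^s$.

We begin with a crude bound. Relative to the Gaussian measure used in \eqref{IBP}, the partition functions of these models lie between $e^{-C\ell^d}$ and $e^{C\ell^d}$, by Jensen's inequality and the quartic term. The same holds after lowering $\nu$ by $2$. Another use of Jensen's inequality shows that $\int|\ph|^2dX$ has expectation at most $C\ell^d$. By invariance in time, all their two-point functions are at most $C\ell^D$.

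Lemma~\ref{ginibre} gives $G^s\le G^*_1$ and $G^*_3\le G$. Write $\int_\partial$ for the integral over pairs $(X,X')$ at equal times that form an oriented edge meeting $\Pi$. An infinitesimal rotation in the colour plane $(1,3)$, applied to $\av{\ph^1(U)\ph^3(Y)}^*$, yields the Ward identity
\[
G_1^*(U,Y)-G_3^*(U,Y)=(1-s)\int_\partial\av{\ph^1(U)\ph^1(X)\,\ph^3(X')\ph^3(Y)}^* .
\]
Using the third inequality of Lemma~\ref{ginibre}, we deduce
\[
G^s(U,Y)\le G(U,Y)+C\ell^D\int_\partial G(X',Y).
\]
By \eqref{massive}, $\int_\partial G^s(X,Y_i)$ is therefore exponentially small in $\ell$, uniformly in $s$. Lemma~\ref{pair} and the crude bound now give
\[
\Big|\frac d{ds}\av F^s\Big|=\frac12\Big|\int_\partial\av{\ph(X)\cdot\ph(X');F}^s\Big|\le C\ell^{C}\sum_i\int_\partial G^s(X,Y_i)\longrightarrow0,
\]
uniformly in $s\in[0,1]$. This proves \ref{RPa}.\qed

\section{Gaussianity of continuum limits: Proof of Theorem~\ref{main}}\label{sec:final}
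We write $L=L_j$, $\Sigma=\Sigma_{L_j}$ and $f_L=f(\cdot/L)$. If $f$ is supported in a fixed compact set, then the support of $f_L$ is covered by boundedly many lattice translates of $[0,L)^d$. Since $G\ge0$, this implies
\begin{equation}\label{sup}
\av{\Phi_j^1(f)^2}\le C\|f\|_\infty^2,
\end{equation}
with $C$ depending on the compact set. By Lemma~\ref{gauss}, all moments converge. The limit is translation invariant, and it inherits Lemmas~\ref{gauss} and~\ref{pair}, as inequalities between measures, as well as Proposition~\ref{RP}\ref{RPa}. Passing to a subsequence, we may assume that $\Sigma/L^{d+2}\to Z$.

\subsection{Reduction to one component}
It suffices to prove that
\begin{equation}\label{goal}
\E[\Phi^1(f)^{2k+2}]=(2k+1)\,\E[\Phi^1(f)^2]\,\E[\Phi^1(f)^{2k}]
\end{equation}
for all $k\ge1$ and all $0\le f\in C_c^\infty(\R^d)$.

To see this, take a monomial of degree $2k$ in $u,\bar u,v,\bar v$ and smear all of its arguments with $f_L$. By \eqref{walk}, its expectation is a combinatorial constant times $\av{\ph^1(f_L)^{2k}}$. Its Wick value is the same constant times $(2k-1)!!\,\av{\ph^1(f_L)^2}^k$. In the limit, the Wick value minus the expectation is a nonnegative measure, and by \eqref{goal} its integral against $f^{\otimes2k}$ is zero for every $f\ge0$. So this measure vanishes. Hence all moments of $\Phi$ are Gaussian, and so is $\Phi$.

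\subsection{Cases \ref{B} and \ref{C}}
Put $\beta:=1$ if $D=4$, and $\beta:=9/8$ if $D\ge5$. For $g\in\ell^2(\Z^D)$ we have
\[
\|g\|_4^2\le C\int\varepsilon(q)^\beta|\hat g(q)|^2\,dq .
\]
For $D=4$ this is the Sobolev inequality. For $D\ge5$ it follows from the Hausdorff--Young and H\"older inequalities, since $\varepsilon^{-2\beta}$ is integrable. For $h=G*f_L+f_L$, Minkowski's inequality therefore gives
\begin{equation}\label{sobolev}
\frac1\Sigma\Big(\sum_x\Big(\int h^2dt\Big)^2\Big)^{1/2}\le\frac1\Sigma\int\|h(\cdot,t)\|_4^2\,dt\le C\int\varepsilon^\beta\hat G\,dm_j+\frac{C_fL^{d-2}}\Sigma,
\end{equation}
where
\[
m_j(dp):=(2\pi)^{-d}\,\Sigma^{-1}\,\hat G(p)\,|\hat f_L(p)|^2\,dp .
\]
The last term of \eqref{sobolev} tends to $0$ by Proposition~\ref{RP}\ref{RPc}. In view of Proposition~\ref{tree}, the identity \eqref{goal} will follow once we show that $\int\varepsilon^\beta\hat G\,dm_j\to0$.

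Applying \eqref{sup} to $f$, to $\partial_tf$ and to the spatial difference quotients of $f$, we get
\begin{equation}\label{tight}
\int\big(1+L^2\omega^2+L^2\varepsilon(q)\big)\,dm_j\le C_f .
\end{equation}
In case \ref{C}, we use $\varepsilon\hat G\le1$ and H\"older's inequality to conclude that $\int\varepsilon^\beta\hat G\,dm_j\le C_fL^{-1/4}$.

In case \ref{B}, \eqref{tight} shows that the images of $m_j$ under $p\mapsto Lp$ are tight. Their limit has the Fourier transform $Y\mapsto\E[\Phi^1(f)\Phi^1(f(\cdot-Y))]$. By regularity this vanishes at infinity, so the limit gives no mass to the coordinate hyperplanes. Hence, with
\[
\mathcal K_\delta:=\{p:\ \delta\le L|p_i|\le1/\delta\text{ for all }i\le d\},
\]
we have $\lim_{\delta\to0}\limsup_jm_j(\mathcal K_\delta^c)=0$. Off $\mathcal K_\delta$ we use $\varepsilon\hat G\le1$.

For $p\in\mathcal K_\delta$, monotonicity gives $\hat G(p')\ge\hat G(p)$ on the cube $\{|p'|_\infty\le\delta/L\}$. For small $\delta$, the Fourier transform of $\mathbf 1_{[0,L)^d}$ has modulus at least $L^d/2$ on this cube. Thus $\Sigma\ge c\delta^dL^d\hat G(p)$, and
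\[
\sup_{\mathcal K_\delta}\varepsilon\hat G\le C\delta^{-d-2}\,\Sigma/L^{d+2}\longrightarrow C\delta^{-d-2}Z=0 .
\]
This proves case \ref{B}.

\subsection{Case \ref{A}}
By case \ref{B} we may assume that $Z>0$. Let $-\gamma$ be the degree of $W$. Choose a test function $f\ge\mathbf 1_{[0,1]^5}$, so that $\E[\Phi^1(f)^2]\ge1$. By \eqref{sup} at the scale $rL$ and Proposition~\ref{RP}\ref{RPc}, for every $r>0$,
\[
r^{10-\gamma}\le\E[\Phi^1(f(\cdot/r))^2]\le C_f\limsup_j\,\Sigma_{rL}/\Sigma_L\le C_f\,r^7/Z .
\]
This forces $\gamma=3$. In particular $W$ has no atom at the origin, and regularity gives $0\le W(X)\le C|X|^{-3}$.

By Lemma~\ref{gauss} all moments now have densities between $0$ and $\haf_W$. Lemma~\ref{pair} and $O(N)$ symmetry give \eqref{Dbound}. So Theorem~\ref{criterion} applies, and
\[
\E[\Phi^2(f)^2\Phi^1(f)^{2k}]=\E[\Phi^1(f)^2]\,\E[\Phi^1(f)^{2k}]
\]
for all test functions $f$. By \eqref{walk}, the left-hand side equals $\E[\Phi^1(f)^{2k+2}]/(2k+1)$. This is \eqref{goal}, and Theorem~\ref{main} is proved.\qed

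\begin{proof}[Proof of Corollary~\ref{cor}]
Fix a countable family of test functions that is dense in the supremum norm on each compact set. At the scale $L=j$, choose a massive state with $\nu\le\nu_c+1$ that approximates the critical state within $1/j$, on all joint moments of order at most $j$ of the variables \eqref{rescale} for the first $j$ test functions. By \eqref{sup} and Lemma~\ref{gauss}, this exhibits the scaling limit as a continuum limit.

Since the convergence takes place along all real $L$, comparing the scales $L$ and $rL$ shows that $\Sigma_{rL}/\Sigma_L$ has a finite positive limit for each $r>0$. This limit is multiplicative and monotone in $r$, hence a power of $r$. So $W$ is homogeneous, and case \ref{A} or \ref{C} of Theorem~\ref{main} applies.
\end{proof}

\begin{thebibliography}{99}
\bibitem{A} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models. Parts I and II, \emph{Comm. Math. Phys.} 86 (1982), 1--48.
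\bibitem{ADC} M. Aizenman and H. Duminil-Copin, Marginal triviality of the scaling limits of critical 4D Ising and $\phi_4^4$ models, \emph{Ann. of Math.} 194 (2021), 163--235.
\bibitem{AS} M. Aizenman and B. Simon, Local Ward identities and the decay of correlations in ferromagnets, \emph{Comm. Math. Phys.} 77 (1980), 137--143.
\bibitem{ACF} C. Arag\~ao de Carvalho, S. Caracciolo and J. Fr\"ohlich, Polymers and $g|\varphi|^4$ theory in four dimensions, \emph{Nuclear Phys. B} 215 (1983), 209--248.
\bibitem{BBS} R. Bauerschmidt, D. C. Brydges and G. Slade, Scaling limits and critical behaviour of the 4-dimensional $n$-component $|\varphi|^4$ spin model, \emph{J. Stat. Phys.} 157 (2014), 692--742.
\bibitem{Ba} K. Baumann, On relativistic irreducible quantum fields fulfilling CCR, \emph{J. Math. Phys.} 28 (1987), 697--704.
\bibitem{Br} J. Bricmont, The Gaussian inequality for multicomponent rotators, \emph{J. Stat. Phys.} 17 (1977), 289--300.
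\bibitem{BFS} D. Brydges, J. Fr\"ohlich and T. Spencer, The random walk representation of classical spin systems and correlation inequalities, \emph{Comm. Math. Phys.} 83 (1982), 123--150.
\bibitem{DLP} W. Driessler, L. Landau and J. F. Perez, Estimates of critical lengths and critical temperatures for classical and quantum lattice systems, \emph{J. Stat. Phys.} 20 (1979), 123--162.
\bibitem{DMPS} H. Duminil-Copin, A. Markar, R. Panis and G. Slade, A random walk approach to high-dimensional critical phenomena, arXiv:2605.21438.
\bibitem{Du} F. Dunlop, Correlation inequalities for multicomponent rotators, \emph{Comm. Math. Phys.} 49 (1976), 247--256.
\bibitem{Dy} E. B. Dynkin, Gaussian and non-Gaussian random fields associated with Markov processes, \emph{J. Funct. Anal.} 55 (1984), 344--376.
\bibitem{F} J. Fr\"ohlich, On the triviality of $\lambda\varphi^4_d$ theories and the approach to the critical point in $d\ge4$ dimensions, \emph{Nuclear Phys. B} 200 (1982), 281--296.
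\bibitem{FSS} J. Fr\"ohlich, B. Simon and T. Spencer, Infrared bounds, phase transitions and continuous symmetry breaking, \emph{Comm. Math. Phys.} 50 (1976), 79--95.
\bibitem{Gi} J. Ginibre, General formulation of Griffiths' inequalities, \emph{Comm. Math. Phys.} 16 (1970), 310--328.
\bibitem{GJ} J. Glimm and A. Jaffe, \emph{Quantum Physics: A Functional Integral Point of View}, 2nd ed., Springer, 1987.
\bibitem{JP} M. Jarnicki and P. Pflug, \emph{Separately Analytic Functions}, European Mathematical Society, 2011.
\bibitem{KPV} H. Kunz, C.-E. Pfister and P.-A. Vuillermot, Inequalities for some classical spin vector models, \emph{J. Phys. A} 9 (1976), 1673--1683.
\bibitem{Pa} R. Panis, Triviality of the scaling limits of critical Ising and $\varphi^4$ models with effective dimension at least four, arXiv:2309.05797.
\bibitem{Po} K. Pohlmeyer, The Jost--Schroer theorem for zero-mass fields, \emph{Comm. Math. Phys.} 12 (1969), 204--211.
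\bibitem{Q} Z. Qiu, Universal rotational invariance of two-point functions in cubic lattice models: Ising, Potts and $O(N)$, arXiv:2611.35889.
\bibitem{R} \emph{Universal rotational invariance of three-dimensional spin models}, preprint, arXiv:2612.26587.
\end{thebibliography}
\end{document}
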